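\documentclass[]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\def \D{\mathcal D}
\def \O{\mathcal O}
\def \Q{\mathcal Q}
\def \Z{\mathbb Z}
\def \C{\mathbb C}
\def \co{\colon\thinspace}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\title[Autoequivalence groups are acylindrically hyperbolic]{Autoequivalence groups of Calabi--Yau and hyperk\"ahler manifolds are acylindrically hyperbolic modulo shifts}
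\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of autoequivalences of the derived category of any projective K3 surface, taken modulo shifts, is acylindrically hyperbolic.
More generally, this holds for all projective strict Calabi--Yau manifolds and all projective hyperk\"ahler manifolds.
The proof exhibits an explicit autoequivalence whose axis is strongly constricting, distances being measured by dimensions of Ext groups.
As a consequence, this autoequivalence stretches all non-zero objects at one and the same purely exponential rate.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts on a Gromov hyperbolic space in such a way that some element is loxodromic and weakly properly discontinuous (WPD)~\cite{BF,Osin}. The model is the mapping class group of a surface acting on its curve graph~\cite{MM,BF}. Many algebraic features of mapping class groups follow from this property alone~\cite{DGO}.

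Let $V$ be a complex projective manifold with trivial canonical bundle, and let $D^b(V)$ be its bounded derived category of coherent sheaves. Mirror symmetry suggests viewing the autoequivalence group $\Aut D^b(V)$ as a mapping class group. Spherical twists play the role of Dehn twists~\cite{ST}, the number
$$i(X,Y)=\sum_{j\in\Z}\dim\Hom(X,Y[j])$$
plays the role of the intersection number~\cite{BK}, and there are notions of entropy and of pseudo-Anosov elements~\cite{DHKK,FFHKL}. The problem addressed here is whether the analogy extends to negative curvature. As the shift is central, the group to consider is
$$G=\Aut D^b(V)/\langle[1]\rangle .$$
One difficulty is that the WPD condition involves all elements of~$G$, while in general one does not even have a list of generators.

We call $V$ \emph{Calabi--Yau} if it has dimension $d\geqslant2$ and $H^j(V,\O_V)=0$ for $0<j<d$. This includes K3 surfaces. We call $V$ \emph{hyperk\"ahler} if it is irreducible holomorphic symplectic of dimension at least~$4$. Every simply connected projective manifold with trivial canonical bundle is a product of manifolds of these two kinds. We prove the following; Theorem~\ref{T:Action} gives more information.

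\begin{theorem}\label{T:main}
If $V$ is a projective Calabi--Yau or hyperk\"ahler manifold, then $G$ is acylindrically hyperbolic.
\end{theorem}

\begin{corollary}\label{C:algebra}
For such $V$, every countable group embeds in a quotient of $\Aut D^b(V)$, and the homogeneous quasimorphisms on $\Aut D^b(V)$ form an infinite-dimensional space. If $\dim V$ is even, the group of autoequivalences acting trivially on $H^*(V,\mathbb Q)$ is acylindrically hyperbolic modulo even shifts.
\end{corollary}

\begin{remark}
Let us compare this with earlier work.

(i) \ For K3 surfaces of Picard rank one, Bayer and Bridgeland~\cite{BB} computed the autoequivalence group by proving a conjecture of Bridgeland~\cite{Bridgeland} in that case. Their description shows that $G$ is virtually free. To our knowledge, this is the only case of Theorem~\ref{T:main} in the literature. In higher Picard rank, the autoequivalences act on the algebraic Mukai lattice through an arithmetic group of real rank two. Our proof does not use stability conditions.

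(ii) \ Certain subgroups are known to be negatively curved. Examples are the groups generated by two spherical twists~\cite{Keating,BK} and the monodromy group associated with the quintic threefold~\cite{BT}. The results on two twists rest on an inequality for intersection numbers due to Keating and to Barbacovi and Kikuta; see also~\cite{Savelyeva}. Proposition~\ref{P:Inequalities}(i) below is of the same kind. The additional input which controls the whole group is Proposition~\ref{P:Inequalities}(ii).

(iii) \ Triviality of the canonical bundle is not enough. If $V$ is an abelian variety, then $G$ has the infinite abelian normal subgroup $V\times\widehat V$ \cite[Chapter~9]{Huybrechts}, so it is not acylindrically hyperbolic.
\end{remark}

\begin{question}
Suppose that $V$ is simply connected with trivial canonical bundle, and that $G$ is acylindrically hyperbolic. Must $V$ be Calabi--Yau or hyperk\"ahler, rather than a non-trivial product?
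\end{question}

The WPD element is explicit. Let $T$ be the spherical twist, or the $\mathbb P$-twist, associated with~$\O_V$. Let $L$ be a very ample line bundle with $h^0(L)\geqslant 3\dim V$, and put
$$x=T^7\circ(-\otimes L).$$
This autoequivalence satisfies the analogue of Thurston's growth estimate for pseudo-Anosov maps.

\begin{proposition}\label{P:Growth}
There is a real number $\lambda\geqslant2$ with the following property. For all non-zero $X,Y\in D^b(V)$ there is $c\geqslant 1$ such that
$$c^{-1}\lambda^m\leqslant i(X,x^mY)\leqslant c\,\lambda^m$$
for all sufficiently large $m$.
\end{proposition}

In the Calabi--Yau case we also show that, for $L$ positive enough, $x$ is pseudo-Anosov in the sense of~\cite{FFHKL} with respect to every full numerical stability condition (Corollary~\ref{C:pA}). That paper gives examples on quintic threefolds.

The strategy has parallels with the work of Calvez and Wiest on Garside groups~\cite{CW}. They project to the axis of a rigid element by an algebraic rule, based on the prefix order. They use convexity to show that this projection is strongly contracting, or equivalently strongly constricting~\cite{ACT}. Then they obtain the WPD property by comparing a segment of the axis with its translates. Our steps are analogous, with the shift in place of the Garside element. Here there are no normal forms, and no Morse property is available to start from. Instead we use a prefix relation defined by global sections, together with the convexity of the sequences $k\mapsto i(x^k\O_V,Z)$. The hyperbolic space is then supplied by the construction of Bestvina, Bromberg and Fujiwara~\cite{BBF}.

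Section~\ref{S:Derived} collects what we need about derived categories and twists. Section~\ref{S:Prefix} introduces the prefix relation. The projection to the axis of~$x$ is constructed in Section~\ref{S:Projection}. In Section~\ref{S:Constriction} we show that it is strongly constricting and deduce Proposition~\ref{P:Growth}. Theorem~\ref{T:main} and Corollary~\ref{C:algebra} are proved in Section~\ref{S:Group}, and Section~\ref{S:Mass} deals with stability conditions.

\section{Derived categories and twists}\label{S:Derived}

Our general reference for this section is~\cite{Huybrechts}.

\begin{notation}
From now on $V$ is a connected projective Calabi--Yau or hyperk\"ahler manifold of dimension~$d$. We write $\D=D^b(V)$ and $\O=\O_V$. Autoequivalences are exact, $\C$-linear, and taken up to isomorphism. We put
$$\Hom^*(X,Y)=\bigoplus_j\Hom(X,Y[j]),\qquad \Gamma X=\Hom^*(\O,X),\qquad |X|=\dim\Gamma X .$$
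In the hyperk\"ahler case, $d=2n$ and $\Gamma\O=\C[h]/(h^{n+1})$ with $h$ of degree~$2$. In both cases $|\O|\leqslant d$.
\end{notation}

The number $i(X,Y)=\dim \Hom^*(X,Y)$ is symmetric by Serre duality. It is subadditive on exact triangles, and it does not change if we shift one argument or apply an autoequivalence to both. An object is a \emph{generator} if the smallest thick subcategory containing it is the whole category. If $L$ is very ample, then $\O\oplus L\oplus\dots\oplus L^d$ is a generator~\cite[Theorem~4]{Orlov}. If $E$ is a generator of~$\D$, then $E^\vee\boxtimes E$ is a generator of $D^b(V\times V)$~\cite[Lemma~3.4.1]{BVdB}.

\begin{lemma}\label{L:Generator}
Let $E$ be a generator.
\begin{itemize}
\item[(i)] For each $X$ there is a constant $c$ such that $i(X,Z)\leqslant c\, i(E,Z)$ for all~$Z$. In particular, $i(E,Z)\geqslant1$ if $Z\neq0$.
\item[(ii)] There is a constant $c$ such that $i(Z,Z')\leqslant c\, i(Z,E)\,i(E,Z')$ for all $Z,Z'$.
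\end{itemize}
\end{lemma}

\begin{proof}
The objects $X$ satisfying (i) form a thick subcategory containing~$E$. For (ii), let $\Phi_{\mathcal K}$ denote the Fourier--Mukai functor with kernel~$\mathcal K$. Consider the kernels for which $i(Z,\Phi_{\mathcal K}Z')$ is bounded by a constant multiple of $i(Z,E)\,i(E,Z')$. They form a thick subcategory containing $E^\vee\boxtimes E$, and hence containing the structure sheaf of the diagonal.
\end{proof}

The next statement replaces the local finiteness of a Cayley graph.

\begin{proposition}\label{P:Proper}
For every generator $E$ and every $c$, the set of $g\in G$ with $i(E,gE)\leqslant c$ is finite.
\end{proposition}

\begin{proof}
Put $W=V\times V$ and $F=E^\vee\boxtimes E$. By Orlov's representability theorem, such an element $g$ is represented by a kernel $\mathcal K\in D^b(W)$, and $i(F,\mathcal K)=i(E,gE)\leqslant c$. Convolution with $\mathcal K$ identifies $\Hom^*(\mathcal K,\mathcal K)$ with the Hochschild cohomology of~$V$. This vanishes in negative degrees and equals $\C$ in degree~$0$. In degree~$1$ it is $H^1(\O)\oplus H^0(\mathcal T_V)$, which vanishes because $h^0(\mathcal T_V)=h^0(\Omega^{d-1})=h^{d-1}(\O)=h^1(\O)=0$. So $\mathcal K$ is indecomposable and rigid.

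We first bound the amplitude of~$\mathcal K$. Choose an embedding $\iota\co W\to\mathbb P^N$. Lemma~\ref{L:Generator}(i) holds on $W$ with the same proof, so the total dimension of the groups $H^q(W,\mathcal K\otimes\iota^*\Omega^p(p))$ is bounded independently of~$g$. By Beilinson's spectral sequence, so is the number of non-zero cohomology sheaves of~$\mathcal K$. Two successive ones have degrees differing by less than $\dim W$, since otherwise the truncation triangle between them would split. After shifting~$\mathcal K$, we therefore have $\dim\Hom(F,\mathcal K[j])\leqslant\nu(j)$ for all~$j$, where $\nu$ is a finitely supported function independent of~$g$.

To\"en and Vaqui\'e \cite[Proposition~3.20]{TV} showed that the objects satisfying such a bound form a stack of finite type. In particular they all occur as fibres of a single perfect complex on $U\times W$, where $U$ is a scheme of finite type over~$\C$. On the other hand, complexes with scalar endomorphisms and no negative self-extensions are parametrized by an algebraic space, locally of finite type, whose tangent space at $\mathcal K$ is $\Hom(\mathcal K,\mathcal K[1])$ \cite{Inaba,Lieblich}. Our kernels are isolated points of this space. They thus determine pairwise disjoint non-empty open subsets of the Noetherian scheme~$U$, so they are finite in number.
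\end{proof}

Let $T$ be the spherical twist along~$\O$ in the Calabi--Yau case, and the $\mathbb P$-twist along~$\O$ in the hyperk\"ahler case. We use the following properties.

\begin{proposition}[\cite{ST,HT}]\label{P:Twist}
The functor $T$ is an autoequivalence. For each $X$ there is an exact triangle $\Psi X\to X\to TX$, whose first map extends the evaluation map $\Gamma X\otimes\O\to X$. Here
\begin{itemize}
\item in the Calabi--Yau case, $\Psi X=\Gamma X\otimes\O$;
\item in the hyperk\"ahler case, $\Psi X$ is the cone of
$$h\otimes1-1\otimes h\co \Gamma X\otimes\O[-2]\to\Gamma X\otimes\O.$$
\end{itemize}
Moreover $T\O\cong\O[-r]$, where $r=d-1$ in the first case and $r=d$ in the second.
\end{proposition}

In particular $\Gamma TX$ is naturally isomorphic to $\Gamma X$, with degrees raised by~$r$.

\begin{definition}
An object $X$ is \emph{pure} if $\Gamma X$ is non-zero and concentrated in a single degree.
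\end{definition}

Purity is preserved by $T^{\pm1}$. Very ample line bundles and their inverses are pure, by Kodaira vanishing. On pure objects the two kinds of twist can be treated together. In the Calabi--Yau case let $C=\O$, and let $u\co\O\to C$ and $v\co C\to\O$ be the identity. In the hyperk\"ahler case define $C,u,v$ by the exact triangle
$$\O[-2]\xrightarrow{\ h\ }\O\xrightarrow{\ u\ }C\xrightarrow{\ v\ }\O[-1].$$

\begin{lemma}\label{L:Pure}
\begin{itemize}
\item[(i)] If $X$ is pure, there is an exact triangle
$$\Gamma X\otimes C\longrightarrow X\longrightarrow TX$$
whose first map, precomposed with $1\otimes u$, is the evaluation map.
\item[(ii)] For every $Z$, the maps $u^*\co\Hom^*(C,Z)\to\Gamma Z$ and $v_*\co\Hom^*(Z,C)\to\Hom^*(Z,\O)$ have rank at least $|Z|/d$. If $Z$ is pure, then $u^*$ is onto.
\end{itemize}
\end{lemma}

\begin{proof}
Only the hyperk\"ahler case needs an argument. If $X$ is pure, then $h$ acts as zero on $\Gamma X$ for degree reasons, and (i) follows. The images in (ii) are the kernels of $h$ acting on $\Gamma Z$ and on $\Hom^*(Z,\O)$. Both spaces have dimension~$|Z|$, and the Jordan blocks of $h$ have size at most $n+1\leqslant d$.
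\end{proof}

\section{A prefix relation for objects}\label{S:Prefix}

In this section we bound $i(Z,Z')$ from below by counting the linear maps $\Gamma Z\to\Gamma Z'$ which come from morphisms.

\begin{definition}
We say that $X$ is a \emph{prefix} of $Y$, and write $X\preccurlyeq Y$, if every linear map $\Gamma X\to\Gamma Y$ is of the form $\Gamma f$ for some $f\in\Hom^*(X,Y)$.
\end{definition}

This relation need not be reflexive. Note that $X\preccurlyeq Y$ if and only if $TX\preccurlyeq TY$.

\begin{lemma}\label{L:Prefix}
Let $X$ and $Y$ be pure line bundles. Then $T^aX\preccurlyeq T^bY$ whenever $b-a\geqslant4$.
\end{lemma}

\begin{proof}
We may assume that $a=0$. Let $\alpha,\beta\in[0,d]$ be the degrees of $\Gamma X$ and $\Gamma Y$. We claim that for $k\geqslant0$,
\begin{equation}\label{E:Degrees}
\Hom(X,T^kY[j])=0\quad\text{if}\quad j>\max(d,\ \beta-\alpha+kr).
\end{equation}
This is clear for $k=0$. By Serre duality, $\Hom^*(X,\O)$ lies in degree $d-\alpha$. Hence, for either kind of twist, $\Hom^*(X,C)$ lies in degrees at most $r+1-\alpha$. By Lemma~\ref{L:Pure}(i), the cone of $T^kY\to T^{k+1}Y$ is a sum of copies of $C[1-\beta-kr]$. Morphisms from $X$ to this cone have degree at most $\beta-\alpha+(k+1)r$, so \eqref{E:Degrees} follows by induction.

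A linear map $\varphi\co\Gamma X\to\Gamma T^bY$ is homogeneous of degree $\delta=\beta-\alpha+br$, and $\delta\geqslant4(d-1)-d\geqslant d$. It defines a morphism $\Gamma X\otimes\O\to T^bY[\delta]$, which extends to $\Gamma X\otimes C$ by Lemma~\ref{L:Pure}(ii). The obstruction to factoring this extension through $X$ lies in
$$\Hom(TX[-1],T^bY[\delta])=\Hom(X,T^{b-1}Y[\delta+1]),$$
which is zero by~\eqref{E:Degrees}. The resulting morphism $X\to T^bY[\delta]$ induces~$\varphi$.
\end{proof}

To pass to arbitrary objects, we attach to $X,Y,Z\in\D$ two subspaces of $\Gamma Z$:
$$\ker(Z,X)=\bigcap_{f\in\Hom^*(Z,X)}\ker\Gamma f,\qquad \im(Y,Z)=\sum_{f\in\Hom^*(Y,Z)}\im\Gamma f .$$

\begin{lemma}\label{L:Compose}
Suppose that $X\preccurlyeq Y$. Then for all $Z,Z'$, the rank of the map $\Gamma\co\Hom^*(Z,Z')\to\Hom_\C(\Gamma Z,\Gamma Z')$, and hence also $i(Z,Z')$, is at least
$$\codim\ker(Z,X)\cdot\dim\im(Y,Z').$$
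\end{lemma}

\begin{proof}
Take $f\in\Hom^*(Z,X)$, $f'\in\Hom^*(Y,Z')$, a linear form $\xi$ on $\Gamma X$ and a vector $y\in\Gamma Y$. The linear map $y\otimes\xi$ comes from $\Hom^*(X,Y)$. Composing with $f$ and~$f'$, we see that $\Gamma f'(y)\otimes(\xi\circ\Gamma f)$ comes from $\Hom^*(Z,Z')$. Now the vectors $\Gamma f'(y)$ span $\im(Y,Z')$, and the forms $\xi\circ\Gamma f$ span the annihilator of $\ker(Z,X)$.
\end{proof}

\begin{lemma}\label{L:Thin}
Let $X$ be pure and let $Z$ be arbitrary. Then both $\dim\im(T^{-1}X,Z)$ and $\codim\ker(Z,TX)$ are at least
$$\frac{|Z|}{d}-\frac{i(X,Z)}{|X|}.$$
\end{lemma}

\begin{proof}
Put $X'=T^{-1}X$, so that $|X'|=|X|$. The triangle $\Gamma X'\otimes C\to X'\to X$ shows that the image of
$$\Hom^*(X',Z)\longrightarrow\Hom_\C(\Gamma X',\Hom^*(C,Z))$$
has codimension at most $i(X,Z)$. Composing with $u^*$ gives the map $f\mapsto\Gamma f$. By Lemma~\ref{L:Pure}(ii), this composite has rank at least $|X||Z|/d-i(X,Z)$. Its image lies in $\Hom_\C(\Gamma X',\im(X',Z))$, which proves the first bound.

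Similarly, the triangle $X\to TX\to\Gamma X\otimes C[1]$ shows that the composite
$$\Hom^*(Z,TX)\longrightarrow\Gamma X\otimes\Hom^*(Z,C)\xrightarrow{1\otimes v_*}\Gamma X\otimes\Hom^*(Z,\O)$$
has rank at least $|X||Z|/d-i(X,Z)$. Its image lies in $\Gamma X\otimes F$, where $F\subset\Hom^*(Z,\O)$ is spanned by the morphisms which factor through a shift of~$TX$. Thus $\dim F\geqslant |Z|/d-i(X,Z)/|X|$. Serre duality says that composition gives a perfect pairing $\Hom^*(Z,\O)\times\Gamma Z\to H^d(\O)$. Under this pairing $F$ annihilates $\ker(Z,TX)$, and the second bound follows.
\end{proof}

\section{Projection to the axis}\label{S:Projection}

\begin{notation}
Fix a very ample line bundle $L$ with $\ell:=h^0(L)\geqslant3d$, and let $x=T^7\circ(-\otimes L)$. The \emph{axis} of $x$ is the sequence of objects $S_k=x^k\O$, $k\in\Z$. For $Z\in\D$ we put $a_k(Z)=i(S_k,Z)$.
\end{notation}

Up to shifts we have $S_{-1}=L^{-1}$, $S_0=\O$ and $S_1=T^7L$. The objects $S_{\pm1}$ are pure, with $|S_{\pm1}|=\ell$. Also $a_0(Z)=|Z|$ and $a_k(xZ)=a_{k-1}(Z)$.

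\begin{lemma}\label{L:Filling}
The sum of any $d+1$ consecutive objects of the axis is a generator.
\end{lemma}

\begin{proof}
Write $\langle\,\cdot\,\rangle$ for the thick closure. We show by induction that $\langle S_0,\dots,S_k\rangle=\langle\O,L,\dots,L^k\rangle$. If this holds for~$k$, then applying $x$ and adjoining $\O$ gives
$$\langle S_0,\dots,S_{k+1}\rangle=\langle\O,T^7L,\dots,T^7L^{k+1}\rangle=\langle\O,L,\dots,L^{k+1}\rangle,$$
because the cone of $Z\to TZ$ always lies in $\langle\O\rangle$. Now take $k=d$ and translate by powers of~$x$.
\end{proof}

\begin{proposition}\label{P:Inequalities}
Let $Z,Z'\in\D$ and $k\in\Z$.
\begin{itemize}
\item[(i)] We have $a_{k-1}(Z)+a_{k+1}(Z)\geqslant3a_k(Z)$.
\item[(ii)] If $a_{k-1}(Z)\leqslant a_k(Z)$ and $a_{k+1}(Z')\leqslant a_k(Z')$, then
$$i(Z,Z')\geqslant\frac{a_k(Z)\,a_k(Z')}{4d^2}.$$
\end{itemize}
\end{proposition}

\begin{proof}
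After applying $x^{-k}$ we may assume that $k=0$. Lemma~\ref{L:Thin}, applied to $L^{-1}$ and to $T^7L$, gives
\begin{equation}\label{E:Thin}
\begin{aligned}
\codim\ker(Z,TL^{-1})&\geqslant a_0(Z)/d-a_{-1}(Z)/\ell,\\
\dim\im(T^6L,Z')&\geqslant a_0(Z')/d-a_1(Z')/\ell .
\end{aligned}
\end{equation}
By Lemma~\ref{L:Prefix}, $TL^{-1}$ is a prefix of both $T^7L$ and $T^6L$.

Apply Lemma~\ref{L:Compose} to the relation $TL^{-1}\preccurlyeq S_1$ and the pair $Z,S_1$. As $\im(S_1,S_1)$ has dimension~$\ell$, we obtain $a_1(Z)\geqslant\ell\, a_0(Z)/d-a_{-1}(Z)$. This proves~(i).

Under the hypotheses of (ii), the right-hand sides in \eqref{E:Thin} are at least $a_0(Z)/2d$ and $a_0(Z')/2d$. It remains to apply Lemma~\ref{L:Compose} to the relation $TL^{-1}\preccurlyeq T^6L$ and the pair $Z,Z'$.
\end{proof}

Let $Z\neq0$. By Proposition~\ref{P:Inequalities}(i), the non-negative integers $a_k(Z)$ form a convex sequence, so the minimum is attained on an interval. If this interval has three or more elements, the same inequality forces the minimum to be zero. By Lemmas~\ref{L:Filling} and~\ref{L:Generator}(i), there are at most $d$ consecutive zeros. In all cases the interval has at most $d$ elements.

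\begin{definition}[Projection to the axis of $x$]
For $Z\neq0$, let $\pi(Z)$ be the least integer $k$ at which $a_k(Z)$ is minimal.
\end{definition}

\begin{lemma}\label{L:Projection}
Let $Z\neq0$.
\begin{itemize}
\item[(i)] We have $\pi(Z[1])=\pi(Z)$ and $\pi(xZ)=\pi(Z)+1$.
\item[(ii)] The sequence $a_k(Z)$ is non-increasing for $k\leqslant\pi(Z)$ and non-decreasing for $k\geqslant\pi(Z)$.
\item[(iii)] If $|k-\pi(Z)|\geqslant d$, then $a_k(Z)\geqslant2^{|k-\pi(Z)|-d}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate, and (ii) follows from convexity. The minimum is not attained at $\pi(Z)\pm d$, so the sequence is at least $1$ there. By Proposition~\ref{P:Inequalities}(i), $a_k\geqslant a_{k\mp1}$ implies $a_{k\pm1}\geqslant2a_k$. This gives~(iii).
\end{proof}

\section{The strong constriction property}\label{S:Constriction}

In a geodesic space, an axis is strongly constricting if every geodesic whose endpoints have distant projections passes close to both projections~\cite{ACT}. The triangle inequality through an intermediate point of the axis is then an equality up to a bounded error. This last property makes sense without geodesics, and we now establish it for the function $\log i$.

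\begin{notation}
For the rest of the paper, $E$ is the generator $S_0\oplus\dots\oplus S_d$.
\end{notation}

\begin{theorem}[Strong constriction]\label{T:Constriction}
There is a constant $K\geqslant1$ such that for all non-zero $Z,Z'\in\D$:
\begin{itemize}
\item[(i)] for every $g\in G$, we have $i(Z,Z')\leqslant K\, i(Z,gE)\,i(gE,Z')$;
\item[(ii)] if $\pi(Z)+d\leqslant k\leqslant\pi(Z')-d$, then $i(Z,Z')\geqslant K^{-1}\, i(Z,x^kE)\,i(x^kE,Z')$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is Lemma~\ref{L:Generator}(ii), applied to $g^{-1}Z$ and $g^{-1}Z'$. In (ii) we may assume that $k=0$. Lemma~\ref{L:Projection}(ii) gives
$$i(x^{-d}E,Z)\leqslant(d+1)\,a_0(Z)\quad\text{and}\quad i(E,Z')\leqslant(d+1)\,a_0(Z').$$
Since $x^{-d}E$ is a generator, Lemma~\ref{L:Generator}(i) bounds $i(E,Z)$ by a fixed multiple of $a_0(Z)$. Finally, the hypotheses of Proposition~\ref{P:Inequalities}(ii) hold by Lemma~\ref{L:Projection}(ii), so $a_0(Z)\,a_0(Z')\leqslant4d^2\,i(Z,Z')$.
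\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Growth}]
Let $b_m=i(E,x^mE)$ and $m_0=|\pi(E)|+d$. Apply Theorem~\ref{T:Constriction} to $x^{-m}E$ and $x^{m'}E$, with $g=1$ and $k=0$. We find that $b_{m+m'}\leqslant Kb_mb_{m'}$ for all $m,m'$, and that $b_{m+m'}\geqslant K^{-1}b_mb_{m'}$ for $m,m'\geqslant m_0$. By Fekete's lemma the limit $\lambda=\lim b_m^{1/m}$ exists. Passing to the limit along multiples of~$m$ gives
\begin{equation}\label{E:Growth}
K^{-1}\lambda^m\leqslant b_m\leqslant K\lambda^m\qquad(m\geqslant m_0).
\end{equation}
As $b_m\geqslant a_m(E)$, Lemma~\ref{L:Projection}(iii) shows that $\lambda\geqslant2$.

Now let $X,Y\neq0$. Two applications of Lemma~\ref{L:Generator}(i) bound $i(X,x^mY)$ by a constant multiple of~$b_m$. For the lower bound, put $k=\pi(X)+d$ and $l=\pi(Y)-d$. If $m$ is large, we can apply Theorem~\ref{T:Constriction}(ii) first at $k$ and then at $m+l$, obtaining
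\[K^2\,i(X,x^mY)\geqslant K\, i(x^kE,x^mY)\geqslant i(x^kE,x^{m+l}E)=b_{m+l-k}.\qedhere\]
\end{proof}

\begin{remark}
By \cite[Theorem~2.6]{DHKK}, the natural logarithm of $\lambda$ is the categorical entropy of~$x$.
\end{remark}

\section{Consequences for the autoequivalence group}\label{S:Group}

Suppose that $G$ acts isometrically on a hyperbolic space with base point~$o$. The element $x$ is \emph{loxodromic} if $m\mapsto x^mo$ is a quasi-isometric embedding. It is \emph{WPD} if for each $R$ there is an $m$ such that only finitely many elements of $G$ move both $o$ and $x^mo$ by at most~$R$. A \emph{quasi-tree} is a geodesic space quasi-isometric to a tree.

\begin{theorem}\label{T:Action}
The group $G$ acts isometrically on a quasi-tree $\Q$ in such a way that
\begin{itemize}
\item[(i)] $x$ is loxodromic and WPD;
\item[(ii)] for every non-zero $Z\in\D$, the subgroup of $G$ which fixes $Z$ up to shift has bounded orbits.
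\end{itemize}
\end{theorem}

Part (ii) applies, for instance, to all spherical twists and $\mathbb P$-twists, to $\Aut(V)$ and to $\operatorname{Pic}(V)$. They behave as reducible mapping classes do on the curve graph.

\begin{notation}
Put $D(Z,Z')=\log_2i(Z,Z')$. When an element $g\in G$ appears in place of an object, it stands for~$gE$. Thus $D$ is symmetric and $G$-invariant, and $D(Z,g)\geqslant0$ for $Z\neq0$.
\end{notation}

By Theorem~\ref{T:Constriction}, Lemma~\ref{L:Projection}(iii), the estimate~\eqref{E:Growth} and Proposition~\ref{P:Proper}, there is $\kappa\geqslant0$ such that the following hold for all non-zero $Z,Z'$, all $g\in G$ and all $j,k\in\Z$.
\begin{itemize}
\item[(D1)] $D(Z,Z')\leqslant D(Z,g)+D(g,Z')+\kappa$.
\item[(D2)] If $k$ lies between $\pi(Z)$ and $\pi(Z')$, at distance at least $d$ from both, then $D(Z,Z')\geqslant D(Z,x^k)+D(x^k,Z')-\kappa$.
\item[(D3)] $|\pi(Z)-k|\leqslant D(Z,x^k)+d$.
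\item[(D4)] $D(x^j,x^k)$ differs from $|j-k|\log_2\lambda$ by at most~$\kappa$.
\item[(D5)] For each $R$, only finitely many $g'\in G$ satisfy $D(g,g')\leqslant R$.
\end{itemize}
In particular $x$ has infinite order in~$G$. Together, (D2) and (D3) show that $\pi$ is coarsely Lipschitz:
\begin{equation}\label{E:Lipschitz}
|\pi(g)-\pi(g')|\leqslant D(g,g')+\kappa+2d\qquad(g,g'\in G).
\end{equation}

The next lemma is the counterpart of the WPD argument in \cite[Section~6]{CW}.

\begin{lemma}\label{L:Translates}
There are an integer $M$ and a finite set $F\subset G$ with the following property: if $\pi(g\langle x\rangle)$ meets both $(-\infty,-M]$ and $[M,\infty)$, then $g\in F\langle x\rangle$.
\end{lemma}

\begin{proof}
By \eqref{E:Lipschitz}, there is an integer $s$ such that $|\pi(g')-\pi(g'x)|\leqslant s$ for all $g'\in G$. Put $k=s+d$ and $M=k+d$. Suppose that $g_1,g_3\in g\langle x\rangle$ satisfy $\pi(g_1)\leqslant-M$ and $\pi(g_3)\geqslant M$. Between them in the sequence $(gx^j)_{j\in\Z}$ there is an element $g_2$ with $|\pi(g_2)|\leqslant s$.

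Apply (D2) to $g_1,g_2$ at $-k$, and to $g_2,g_3$ at~$k$. By (D1) we may replace $x^{\pm k}$ by $1$ at a bounded cost. So there is a constant $c$, independent of~$g$, with
$$D(g_1,g_2)+D(g_2,g_3)\geqslant D(g_1,1)+2D(1,g_2)+D(1,g_3)-c.$$
On the other hand, (D4) and (D1) give
$$D(g_1,g_2)+D(g_2,g_3)\leqslant D(g_1,g_3)+3\kappa\leqslant D(g_1,1)+D(1,g_3)+4\kappa.$$
Hence $2D(1,g_2)\leqslant c+4\kappa$, and (D5) confines $g_2$ to a finite set.
\end{proof}

Let $H$ be the subgroup of all $g\in G$ such that $gx^ag^{-1}=x^b$ for some non-zero integers $a,b$.

\begin{lemma}\label{L:Elementary}
The subgroup $\langle x\rangle$ has finite index in~$H$. The sets $\pi(gH)$, for $g\notin H$, have uniformly bounded diameter.
\end{lemma}

\begin{proof}
The diameter of $\pi(g\langle x\rangle)$ depends only on the double coset $\langle x\rangle g\langle x\rangle$. If it is at least~$2M$, then Lemma~\ref{L:Translates} applies to $x^{-m}g$ for some~$m$. So this happens for only finitely many double cosets.

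If the diameter is infinite, the lemma applies to $x^{-m}g$ for infinitely many~$m$. Two of the cosets $x^{-m}g\langle x\rangle$ then coincide, whence $g\in H$. Conversely, if $gx^ag^{-1}=x^b$ with $b\neq 0$, then $\pi(gx^{aq})=\pi(g)+bq$ for all~$q$, and the diameter is infinite.

Thus $H$ is a finite union of double cosets. By the definition of~$H$, each of them is a finite union of cosets of~$\langle x\rangle$. This proves the first claim. We have also shown that $\diam\pi(g\langle x\rangle)$ is uniformly bounded for $g\notin H$. The second claim follows from this, the first claim and~\eqref{E:Lipschitz}.
\end{proof}

Fix a finite generating set of~$H$. It makes each left coset $Y\in G/H$ into a graph quasi-isometric to a line, and $G$ permutes these graphs isometrically. For $Z\neq0$, let $\rho_Y(Z)$ be the set of $y\in Y$ minimizing the positive integer $i(Z,yE)$. Clearly $\rho_{gY}(gZ)=g\rho_Y(Z)$. As in \cite[Section~4]{CW}, this closest-point projection agrees coarsely with~$\pi$.

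\begin{lemma}\label{L:Closest}
The set $\rho_H(Z)$ lies within a bounded distance of $x^{\pi(Z)}$ in the graph~$H$, the bound being independent of~$Z$.
\end{lemma}

\begin{proof}
Let $y\in\rho_H(Z)$, and write $y=x^mf$ with $f$ in a fixed finite set of coset representatives. By (D1) and the minimality of~$y$, there is a uniform constant $c$ such that $D(Z,x^m)\leqslant D(Z,x^k)+c$ for all~$k$. Recall that $\pi(x^m)=m+\pi(E)$. If this is within $2d$ of $\pi(Z)$, we are done. Otherwise (D2) applies to $Z$ and $x^m$ at one of the integers $k=\pi(Z)\pm d$. It gives $D(x^k,x^m)\leqslant c+\kappa$, so $|m-k|$ is bounded by~(D4).
\end{proof}

For a coset $Y'\neq Y$, let $\rho_Y(Y')$ be the union of the sets $\rho_Y(g)$ over $g\in Y'$. Suppose that each of $A,B$ is either a coset other than $Y$ or a single non-zero object. Then we put
$$d_Y(A,B)=\diam_Y(\rho_Y(A)\cup\rho_Y(B)).$$
We now verify the projection axioms of~\cite{BBF}. The second one goes back to Behrstock~\cite{Behrstock}.

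\begin{proposition}\label{P:Axioms}
There is a constant $\theta$ such that:
\begin{itemize}
\item[(P0)] $\diam\rho_Y(Y')\leqslant\theta$ for all distinct cosets $Y,Y'$;
\item[(P1)] for distinct cosets $Y,Y',Y''$, the numbers $d_Y(Y',Y'')$ and $d_{Y'}(Y,Y'')$ are not both greater than~$\theta$;
\item[(P2)] if $A$ is a coset or an element of~$G$, and $B$ is a coset or a non-zero object, then $d_Y(A,B)>\theta$ for only finitely many~$Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Lemmas~\ref{L:Elementary} and~\ref{L:Closest} give (P0) for all large~$\theta$. We claim that, for $\theta$ large enough, $d_Y(A,B)>\theta$ implies the existence of $y\in Y$ such that
\begin{equation}\label{E:Between}
D(a,b)>\max\big(D(a,y),\,D(y,b)\big)\qquad\text{for all }a\in A,\ b\in B.
\end{equation}
By equivariance we may assume that $Y=H$. The sets $\pi(A)$ and $\pi(B)$ have bounded diameter, and by Lemma~\ref{L:Closest} they are far apart if $\theta$ is large. Choose an integer $k$ between them, at distance more than $d+\kappa$ from both, and let $y=x^k$. By (D3), both $D(a,y)$ and $D(y,b)$ exceed~$\kappa$. Now (D2) gives~\eqref{E:Between}.

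Suppose that (P1) fails. Let $y\in Y$ and $y'\in Y'$ be the points provided by the claim, and let $z\in Y''$. Then $D(y',z)>D(y,z)>D(y',z)$, a contradiction.

For (P2), fix $a\in A$ and $b\in B$. Each coset $Y$ in question contains an element $y$ with $D(a,y)<D(a,b)$. By (D5) there are finitely many such elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Action}]
Since (P0)--(P2) hold, Theorems A, B and 4.13 of~\cite{BBF} provide a quasi-tree $\Q$ with an isometric $G$-action and the following properties.
\begin{itemize}
\item[(a)] The graphs $Y\in G/H$ embed isometrically, disjointly and equivariantly in~$\Q$.
\item[(b)] For $Y'\neq Y$, the nearest-point projection of $Y'$ to $Y$ in $\Q$ has uniformly bounded diameter.
\item[(c)] There is a constant $c$ such that for all $g,g'\in G$,
$$d_\Q(g,g')\leqslant c+c\sum_{Y:\ d_Y(g,g')>2\theta}d_Y(g,g').$$
\end{itemize}
For the threshold in (c), we take the parameter of the construction sufficiently large. Note that the distances used in \cite[Theorem~4.13]{BBF} differ from our $d_Y(g,g')$ by a bounded amount, independent of this parameter.

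(i) Take $1\in H$ as base point. By (a) and Lemma~\ref{L:Elementary}, $x$ is loxodromic. Suppose that $g$ moves both $1$ and $x^m$ by at most~$R$. Then the nearest-point projection of $gH$ to $H$ has diameter at least $d_\Q(1,x^m)-4R$. If $m$ is large in terms of~$R$, then (b) forces $g\in H$. So $g$ lies in the ball of radius $R$ of the graph~$H$, which is finite.

(ii) Fix $Z\neq0$. By (P2), there are numbers $q$ and $t$ such that $d_Y(1,Z)\leqslant t$ for all~$Y$, and $d_Y(1,Z)>\theta$ for at most $q$ cosets~$Y$. If $g$ fixes $Z$ up to shift, then $d_Y(g,Z)=d_{g^{-1}Y}(1,Z)$. Hence $d_Y(1,g)\leqslant2t$ for all~$Y$, and $d_Y(1,g)>2\theta$ for at most $2q$ cosets. By (c), $d_\Q(1,g)\leqslant c+4cqt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:Prefix}, we have $i(L,T^kL)\geqslant\ell^2>i(L,L)$ for all $k\geqslant4$. So $T$ has infinite order in~$G$. As $T$ fixes $\O$ up to shift, Lemma~\ref{L:Projection}(i) shows that $\langle T\rangle\cap\langle x\rangle$ is trivial. Thus $G$ is not virtually cyclic. In view of Theorem~\ref{T:Action}(i), it is acylindrically hyperbolic \cite[Theorem~1.2]{Osin}.
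\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:algebra}]
The first two properties hold for all acylindrically hyperbolic groups, by \cite[Theorem~8.1]{DGO} and by~\cite{BF}. They pass from $G$ to any group mapping onto~$G$.

If $d$ is even, then $T$ acts on cohomology as a reflection in the Calabi--Yau case, and trivially in the hyperk\"ahler case~\cite{ST,HT}. The kernel of the action on cohomology therefore contains~$T^2$, and the shifts it contains are the even ones. Its image in $G$ is an infinite normal subgroup, which is acylindrically hyperbolic by \cite[Corollary~1.5]{Osin}.
\end{proof}

\section{Consequences for mass growth}\label{S:Mass}

In this section $V$ is Calabi--Yau. A pseudo-Anosov map preserves no proper essential subsurface, and $x$ has the corresponding property.

\begin{proposition}\label{P:Irreducible}
If $\D'\subset\D$ is a non-zero thick subcategory with $x\D'=\D'$, then $\D'=\D$.
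\end{proposition}

\begin{proof}
By Lemma~\ref{L:Projection}(i), there are $Z,Z'\in\D'$ with $\pi(Z)\leqslant-d$ and $\pi(Z')\geqslant d$. Both right-hand sides in \eqref{E:Thin} are then positive. Put $W=T^{-1}Z'$, so that $\im(T^5L,W)\neq0$. Lemma~\ref{L:Prefix} gives $TL^{-1}\preccurlyeq T^5L$. By Lemma~\ref{L:Compose}, there are homogeneous elements $b\in\Gamma Z$ and $f\in\Hom^*(Z,W)$ with $f\circ b\neq0$.

Being a non-zero element of $\Gamma W$, the morphism $f\circ b$ is the composite of a split injection $\iota$ of a shift of $\O$ into $\Gamma W\otimes\O$ with the evaluation map. Now pass to the Verdier quotient $\D/\D'$. There $f\circ b$ vanishes, since it factors through a shift of~$Z$. The evaluation map becomes invertible, since its cone is~$Z'$. So $\iota$ vanishes in the quotient, which means that $\O\in\D'$. Then $\D'$ contains the whole axis, and Lemma~\ref{L:Filling} concludes the proof.
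\end{proof}

Let $\mathcal N$ be the numerical Grothendieck group of~$V$. A Bridgeland stability condition $\sigma$ on $\D$ is \emph{full numerical} if its central charge factors through $\mathcal N$ and it has the support property with respect to~$\mathcal N$. The mass $m_\sigma(Z)$ then bounds the norm of the class of $Z$ in~$\mathcal N$, up to a constant factor. Put
$$\gamma(Z)=\limsup_{k\to\infty}\frac1k\log m_\sigma(x^kZ).$$
Following~\cite{FFHKL}, we call $x$ \emph{pseudo-Anosov} with respect to $\sigma$ if $\gamma$ takes the same positive value on all non-zero objects.

\begin{corollary}\label{C:pA}
Suppose in addition that $h^0(L)>2\rk\mathcal N$. Then $x$ is pseudo-Anosov with respect to every full numerical stability condition on~$\D$.
\end{corollary}

\begin{proof}
The mass is additive on direct sums and subadditive on exact triangles~\cite{Ikeda}. So for $Z\neq0$, the objects $Z'$ with $\gamma(Z')\leqslant\gamma(Z)$ form a thick subcategory, which is non-zero and $x$-invariant. By Proposition~\ref{P:Irreducible}, $\gamma$ is constant on non-zero objects. Its value is at least the logarithm of the spectral radius of $x$ on~$\mathcal N$.

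The functor $T^7$ acts on $\mathcal N$ by $w\mapsto w-e\,\chi(\O,w)[\O]$, where $e=7$ if $d$ is odd and $e=1$ if $d$ is even. Tensoring with $L$ is unipotent, so the trace of $x$ is $\rk\mathcal N-e\ell$. Its absolute value exceeds $\rk\mathcal N$, and hence the spectral radius is greater than~$1$.
\end{proof}

\end{document}
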